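\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\ep}{\epsilon}
\newcommand{\IIC}{\mathrm{IIC}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rad}{rad}

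\begin{document}
\title{Weyl Law and the Density of States for Critical Percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the low-energy asymptotics of the integrated density of states $N$ of the percolation Laplacian at the critical probability, in high dimensions and on the triangular lattice. In these two regimes this answers a question of M\"uller and Stollmann. In high dimensions, $N(E)-N(0)$ is asymptotically linear, and is equivalent to one twelfth of the probability that the cluster of the origin reaches effective resistance $1/E$. On the triangular lattice it is regularly varying of index $2/d_w$, where $d_w$ is the walk dimension.

We also prove Weyl's law, almost surely and with a power-saving remainder, for the Laplacian on the $\mathrm{CLE}_6$ gaskets, which are the scaling limits of planar critical clusters. It follows from a lattice estimate, uniform in the energy, that compares the eigenvalue counting function of each large cluster with the density of states of the incipient infinite cluster.
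\end{abstract}

\section{Introduction}

Weyl's theorem of 1911 \cite{Weyl} says that a bounded domain $X\subset\R^d$ has about $c_d|X|\lambda^{d/2}$ Dirichlet eigenvalues below a large number $\lambda$. On the lattice $\Z^d$ the same exponent appears at low energy, where the number of states per site below $E$ is of order $E^{d/2}$. Alexander and Orbach \cite{AO} predicted in 1982 that the density of states of critical percolation also follows a power law, with an anomalous exponent determined by the growth of volume and of electrical resistance.

Let $\omega$ be the open subgraph of a Bernoulli percolation and $\Delta_\omega\geq0$ its graph Laplacian, also called the Neumann Laplacian. The \textbf{integrated density of states} is
\[
N(E)=\E\,\langle\delta_0,\one_{[0,E]}(\Delta_\omega)\delta_0\rangle .
\]
Its behaviour as $E\to0^+$ is understood on both sides of the critical point.

\begin{thm}[Kirsch--M\"uller \cite{KM}, M\"uller--Stollmann \cite{MS1}]
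For bond percolation on $\Z^d$, $d\geq2$, as $E\to0^+$,
\[
N(E)-N(0)=\exp\big(-E^{-1/2+o(1)}\big)\ \text{ if }0<p<p_c,\qquad
N(E)-N(0)\asymp E^{d/2}\ \text{ if }p_c<p<1 .
\]
\end{thm}

The case $p=p_c$ was posed as an open problem in \cite[\S2]{MS1} and again in the survey \cite{MS2}. In the plane, upper and lower power bounds with different exponents are known; see \cite{So} and the discussion in \cite{MS2}.

Much has since been learned about individual large clusters. The exponent of the almost sure return probability on the incipient infinite cluster was found in high dimensions by Kozma and Nachmias \cite{KN}, and shown to exist on the triangular lattice by \DJ ankovi\'c, Markering, Miller and Yuan \cite{DMMY}. Scaling limits of clusters with their resistance metrics were obtained in high dimensions by Blanc-Renaudie and Hutchcroft \cite{BH}, and in the plane in \cite{DMMY}, building on \cite{MY}. These limits describe any fixed number of eigenvalues of a macroscopic cluster. The density of states involves clusters of all sizes at once, and Weyl's law concerns eigenvalues of unbounded index. In this paper we prove the uniform estimates needed for both questions and obtain asymptotic equivalents in each.

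\subsection{Notations and Assumptions}

On a graph $G$ we use the energy $\cE(u)=\sum_{\{x,y\}}(u(x)-u(y))^2$, summed over the edges, and the associated operator $\Delta_G$ on $\ell^2(G)$. The effective resistance between connected vertices is $R(x,y)=\sup_u |u(x)-u(y)|^2/\cE(u)$.

\begin{defn}
A \emph{measured resistance space} $X=(X,R,\mu)$ is a compact resistance metric space in the sense of Kigami \cite{Ki}, with a finite Borel measure of full support. We write $|X|=\mu(X)$ and $\rho(X)=\max_{x,y}R(x,y)$. Its Laplacian on $L^2(\mu)$ has eigenvalues $0=\lambda_0<\lambda_1\leq\lambda_2\leq\cdots$, and we set
\[
\N_X(\lambda)=\#\{j: 0<\lambda_j\leq\lambda\}.
\]
\end{defn}

A finite connected graph with counting measure is an example. For any finite graph $G$, $\N_G$ again counts the positive eigenvalues. The open cluster of $x$ is $\cC(x)$. Constants $c,C>0$ depend only on the model, and $\|\cdot\|_p$ is the $L^p(\PP)$ norm. From now on $p=p_c$.

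\medskip\noindent\textbf{High dimensions.} This means bond percolation on $\Z^d$, either nearest-neighbour with $d$ sufficiently large, or sufficiently spread-out with $d>6$. More generally, it suffices that $d>6$ and that hypotheses (A) and (B) of \cite{BH} hold. Let $(\cT,d_\cT,\mu_\cT,o)$ be the continuum random tree of unit mass coded by the standard Brownian excursion. Parts (1) and (2) below are from \cite{BH}, in the form recorded in \cite[Theorem 2.1]{CCF}, and part (3) is from \cite{KN}.

\begin{thm}[\cite{BH,KN}]\label{inputH}
In high dimensions there are constants $A_1,A_2,C_0>0$ with the following properties.
\begin{enumerate}[(1)]
\item $\PP(|\cC(0)|\geq v)\sim A_1v^{-1/2}$ as $v\to\infty$.
\item Condition on $|\cC(0)|\geq v$. Divide the resistance metric of $\cC(0)$ by $A_2\sqrt v$ and its counting measure by $v$. As $v\to\infty$, the resulting space, rooted at $0$, converges in law to $(\cT,\sqrt S\,d_\cT,S\mu_\cT,o)$ in the rooted Gromov--Hausdorff--Prokhorov (GHP) topology. Here $S$ is independent of $\cT$ and $\PP(S\geq z)=z^{-1/2}$ for $z\geq1$.
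\item For percolation with parameter $p_c$ on any subgraph of the lattice, the probability that some vertex lies at intrinsic distance $\ell$ from a given vertex is at most $C_0/\ell$.
\end{enumerate}
\end{thm}

\noindent\textbf{The plane.} This means site percolation with $p=1/2$ on the triangular lattice. We identify the sites with $\Z^2$ by a lattice basis, and measure distances and diameters in the sup norm of these coordinates. The ball of radius $a$ about $x$ is $B(x,a)$. A \emph{box of side $n$} is a translate of $\Lambda_n=[0,n)^2\cap\Z^2$. For a box $Q$ and odd $k$, $kQ$ is the concentric box with $k$ times the side, and $\partial Q$ is the set of sites of $Q$ with a neighbour outside $Q$. The graph induced by the open sites of $Q$ is $\omega_Q$. Functions attached to vertices of $\omega$ are set to zero at closed sites.

\begin{thm}[{\cite[Theorem 1.1 and Corollary 1.2]{DMMY}, \cite{MY}}]\label{inputP}
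There are positive sequences $M_n\asymp n^2\,\PP(0\lr\partial B(0,n))$ and $R_n=n^{\beta+o(1)}$, with $\beta\in[\frac34,\frac43]$, such that the following holds for each $m\geq1$. Among the open and closed clusters of $\Lambda_n$, take the one with the $m$-th largest Euclidean diameter. Let $X^{(m)}_n$ be this cluster with its resistance metric divided by $R_n$, its counting measure divided by $M_n$, and the map $x\mapsto x/n$ into $[0,1]^2$. Then $X_n^{(m)}$ converges in law, in the GHP topology for spaces carrying a continuous map, to a measured resistance space $X^{(m)}$ with a map into $[0,1]^2$.
\end{thm}

The spaces $X^{(m)}$ are the \emph{$\mathrm{CLE}_6$ gaskets}. The convergence includes that of the image set and of the image measure in $[0,1]^2$. Put
\[
d_f=\frac{91}{48},\qquad d_w=d_f+\beta>2,\qquad \theta=\frac{d_f}{d_w},\qquad T_n=M_nR_n,\qquad r(E)=\min\{n:T_n\geq1/E\}.
\]
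We check in Appendix~\ref{appA} that $M_n$, $R_n$, $T_n$ are regularly varying of indices $d_f$, $\beta$, $d_w$. Finally, let $\E^{\IIC}_x$ be expectation for Kesten's incipient infinite cluster \cite{Ke}, that is, for the limit of $\PP(\,\cdot\mid x\lr\partial B(x,L))$ as $L\to\infty$. Its integrated density of states is
\[
\nu(E)=\E_0^{\IIC}\langle\delta_0,\one_{[0,E]}(\Delta_\omega)\delta_0\rangle .
\]

\subsection{Main Results}

In high dimensions the exponent is $1$, and the amplitude obeys a universal relation.

\begin{thm}\label{thmH}
In high dimensions, the limit $a_*=\lim_{u\to\infty}u\,\PP\big(\max_{x\in\cC(0)}R(0,x)\geq u\big)$ exists in $(0,\infty)$, and
\[
N(E)-N(0)\sim\frac{a_*}{12}\,E,\qquad E\to0^+ .
\]
\end{thm}

In the plane, we first compare each cluster with the incipient infinite cluster.

\begin{thm}\label{thmL}
In the plane, there is a constant $C$ such that for all $n$ and all $E\in[C/T_n,1]$,
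\[
\E\sum_{\cC}\big(\N_\cC(E)-\nu(E)|\cC|\big)^2\leq C\,(ET_n)^{2\theta-1/125},
\]
where the sum runs over the clusters of $\omega_{\Lambda_n}$.
\end{thm}

Combining this estimate, and the bounds that lead to it, with Theorem~\ref{inputP} gives the following two theorems.

\begin{thm}[Density of states]\label{thmD}
In the plane, there are $c_1,c_2\in(0,\infty)$ such that, as $E\to0^+$,
\begin{equation}\label{dos}
N(E)-N(0)\sim\frac{c_1}{r(E)^2},\qquad\qquad \nu(E)\sim\frac{c_2}{M_{r(E)}} .
\end{equation}
In particular, these functions are regularly varying at $0$, of indices $2/d_w$ and $\theta$ respectively.
\end{thm}

\begin{thm}[Weyl's law]\label{thmW}
With the same deterministic constant $c_2$, for every $m$, almost surely,
\[
\N_{X^{(m)}}(\lambda)=c_2\,|X^{(m)}|\,\lambda^{\theta}+O\big(\lambda^{\theta-1/500}\big),\qquad\lambda\to\infty .
\]
\end{thm}

\begin{rem}
\begin{itemize}
\item By Theorem~\ref{thmW}, the spectrum of a gasket determines its mass. The numerical savings in Theorems~\ref{thmL} and~\ref{thmW} have not been optimized.
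\item Let $p_t$ be the kernel of $e^{-t\Delta_\omega}$. Karamata's theorem \cite[\S1.7]{BGT} turns the results into heat kernel asymptotics as $t\to\infty$. In high dimensions $\E[p_t(0,0)-1/|\cC(0)|]\sim a_*/(12t)$. In the plane $\E_0^{\IIC}p_t(0,0)\sim\Gamma(1+\theta)\,c_2/M_{r(1/t)}$.
\item M\"uller and Stollmann also ask about the Dirichlet percolation Laplacian at its upper spectral edge. On the nearest-neighbour lattice the two questions are equivalent by a symmetry \cite[\S2]{MS1}, so Theorem~\ref{thmH} answers both.
\end{itemize}
\end{rem}

\subsection{Main ideas and outline of the proof}

Heuristically, a state of energy $E$ in the plane has wavelength $r(E)$. A box of that side should then carry a bounded number of positive eigenvalues below $E$. It contains $r(E)^2$ sites, and about $M_{r(E)}$ sites of a large cluster that meets it. This explains \eqref{dos}.

The proofs separate one range of cluster sizes, where the scaling limit applies, from two tails. The tasks are as follows.
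\begin{enumerate}[(1)]
\item Relate eigenvalues to resistances (\S\ref{secDet}). The trace of the inverse Laplacian is an average resistance, and this identity produces the factor $1/12$.
\item In high dimensions, show that a large value of the spectral function forces a long, thin intrinsic ball (\S\ref{secH}).
\item In the plane, upgrade the convergence in law of each single cluster to moment bounds for all clusters together (\S\ref{secR}).
\item Write the counting function as a sum of local terms, up to a bounded error per box, and show that distant terms are nearly uncorrelated (\S\ref{secL}).
\item Pass to the scaling limit (\S\ref{secS}).
\end{enumerate}

\subsection{Outlook}

\textbf{Other lattices.} We do not treat the intermediate dimensions or bond percolation on $\Z^2$. According to \cite{DMMY}, Theorem~\ref{inputP} extends to the square lattice once convergence to $\mathrm{CLE}_6$ is available there, and this convergence has been announced in \cite{OAI}. We expect our arguments to carry over.

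\noindent\textbf{Constants.} The values of $\beta$, $c_1$ and $c_2$ are not determined here, and neither is the true order of the remainder in Theorem~\ref{thmW}.

\subsection{Bracketing along Boxes vs.\ Minimal Cuts}

Weyl laws on self-similar fractals and on the continuum random tree are proved by Dirichlet--Neumann bracketing and renewal theory \cite{KL,CH}. That method needs an exact decomposition into rescaled copies. In Liouville quantum gravity \cite{BW}, the heat trace can be written in terms of ordinary Brownian bridges. A percolation cluster offers neither structure. Bracketing along the sides of a box also fails, because the number of severed edges diverges in the scaling limit while the number of eigenvalues to be counted stays bounded.

We cut along a minimal edge cut in an annulus around the box. At criticality the size of this cut has an exponential tail, uniformly in the scale. The resulting error in the counting function is therefore bounded at every scale and every energy.

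\section{Eigenvalues and Effective Resistance}\label{secDet}

We start with three standard deterministic facts. Note that multiplying $R$ by $a$ and $\mu$ by $b$ divides every eigenvalue by $ab$.

\begin{lem}\label{det}
\begin{enumerate}[(1)]
\item If $G'$ is obtained from a finite graph $G$ by deleting $k$ edges, then $|\N_G(E)-\N_{G'}(E)|\leq k$ for all $E>0$.
\item For a measured resistance space $X$,
\begin{equation}\label{trace}
\sum_{j\geq1}\frac1{\lambda_j}=\frac1{2|X|}\iint R\,d\mu\,d\mu,\qquad\text{and hence}\qquad \N_X(E)\leq\tfrac12E\,|X|\,\rho(X).
\end{equation}
\item Suppose that measured resistance spaces $X_i$ converge to another, $X$, in the GHP topology. If $E_i\to E>0$ and $E$ is not an eigenvalue of $X$, then $\N_{X_i}(E_i)\to\N_X(E)$.
\end{enumerate}
\end{lem}

\begin{proof}
The operator $\Delta_G-\Delta_{G'}$ is nonnegative of rank at most $k$. So deleting the edges increases the number of eigenvalues in $[0,E]$ by an amount in $[0,k]$. The same is true of the multiplicity of $0$, and (1) follows.

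Fix $o\in X$. The kernel $\frac12(R(o,x)+R(o,y)-R(x,y))$ is the reproducing kernel of the energy on functions vanishing at $o$ \cite[Chapter 4]{Ki}. Let $P$ be the projection onto functions of mean zero, and regard $R$ as an integral operator. The inverse of the Laplacian on the range of $P$ is then $-\frac12PRP$. This nonnegative operator has a continuous kernel, and Mercer's theorem gives \eqref{trace}.

For each $k\geq1$, $\sum_{j\geq1}\lambda_j^{-k}=\operatorname{Tr}(-\frac12PRP)^k$ is a polynomial in $1/|X|$ and in integrals of products of distances. It is therefore continuous under GHP convergence. Hence the measures $\sum_{j\geq1}\lambda_j^{-1}\delta_{1/\lambda_j}$ of the spaces $X_i$ have uniformly bounded supports and converge weakly to that of $X$. This gives (3).
\end{proof}

In both of our models all clusters are almost surely finite. Define the spectral function
\[
e(x)=e_E(x)=\langle\delta_x,\one_{(0,E]}(\Delta_\omega)\delta_x\rangle,\quad\text{so that}\quad N(E)-N(0)=\E\,e(0),\quad \sum_{x\in\cC}e(x)=\N_\cC(E).
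\]
We will use the mass transport principle in the following form. If $u(x,\omega)\geq0$ is covariant under translations by $s\Z^d$, and $q$ is a fundamental domain of $s\Z^d$, then
\begin{equation}\label{mtp}
\E\sum_{x\in q}u(x)=\E\sum_{x\in q}\frac1{|\cC(x)|}\sum_{y\in\cC(x)}u(y).
\end{equation}

\section{Density of States in High Dimensions}\label{secH}

In this section $\cC=\cC(0)$ and $e=e_E(0)$. We write $\mathcal B(\ell)$ for the intrinsic ball of radius $\ell$ about $0$, and $\rad$ for the largest intrinsic distance from $0$ in $\cC$.

\subsection{Tail estimates}

The first lemma is a known consequence of the method of \cite{KN}; compare \cite{HN,Hu2}. We include the proof.

\begin{lem}\label{thin}
For integers $\ell\geq1$ and real $v>0$, we have $\PP(\rad\geq\ell,\ |\mathcal B(\ell)|\leq v)\leq C\ell^{-1}\exp(-c\ell^2/v)$.
\end{lem}

\begin{proof}
The event is empty unless $v>\ell$. Call a level $j$ \emph{thin} if at most $4v/\ell$ vertices lie at intrinsic distance $j$ from $0$, and let $h=\lceil8C_0v/\ell\rceil\leq Cv/\ell$. Let $j_1$ be the first thin level $\geq\ell/2$, and $j_{i+1}$ the first thin level $\geq j_i+h$. On our event at least $\ell/4$ levels in $[\ell/2,\ell]$ are thin. Hence level $j_k$ is nonempty for $k=\lceil\ell/(4h)\rceil$.

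By Theorem~\ref{inputH}(3), level $j_1$ is nonempty with probability at most $2C_0/\ell$. Condition on the breadth-first exploration up to level $j_i$. If level $j_{i+1}$ is nonempty, then one of at most $4v/\ell$ vertices reaches intrinsic distance $h$ in the unexplored subgraph. This has conditional probability at most $(4v/\ell)C_0/h\leq\frac12$. The total probability is thus at most $(2C_0/\ell)2^{1-k}$.
\end{proof}

\begin{prop}\label{tailH}
For all small $E$ and all $\ep\in(0,1]$,
\[
\E\,e^2\leq CE^{5/3},\qquad\qquad \E\big[e;\ |\cC|<\ep E^{-2/3}\big]\leq C\sqrt\ep\,E .
\]
\end{prop}

\begin{proof}
If $e>0$ then $\N_\cC(E)\geq1$, so \eqref{trace} gives $E|\cC|\rad\geq1$. By Theorem~\ref{inputH}(3),
\begin{equation}\label{smallH}
\PP\big(e>0,\ |\cC|<\ep E^{-2/3}\big)\leq C_0\,\ep E^{1/3}.
\end{equation}
Taking $\ep=1$ and using Theorem~\ref{inputH}(1), we get $\PP(e>0)\leq CE^{1/3}$.

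Suppose next that $e\geq a>0$, and let $u=e^{-1/2}\one_{(0,E]}(\Delta_\omega)\delta_0$. This function has norm one and mean zero on $\cC$, with $u(0)=\sqrt e$ and $\cE(u)\leq E$. Therefore $|u(y)-u(0)|^2\leq E\ell$ for $y\in\mathcal B(\ell)$. Since $u$ takes a nonpositive value on $\cC$, we have $\rad\geq a/E$. Since $u\geq\sqrt a/2$ on $\mathcal B(a/(4E))$, this ball has at most $4/a$ vertices. Lemma~\ref{thin}, with $a=zE^{2/3}$ and $\ell=\lfloor a/(4E)\rfloor$, gives
\[
\PP(e\geq zE^{2/3})\leq CE^{1/3}\exp(-cz^3),\qquad z\geq1 .
\]
Together with the bound on $\PP(e>0)$, this proves the first estimate. The second follows from the first, \eqref{smallH} and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Proof of Theorem \ref{thmH}}

Fix $\ep\in(0,1]$ and let $v=\ep E^{-2/3}$. By \eqref{mtp},
\[
\E\big[e;\ |\cC|\geq v\big]=\frac{\PP(|\cC|\geq v)}{v}\ \E\Big[\frac{v\,\N_\cC(E)}{|\cC|}\ \Big|\ |\cC|\geq v\Big].
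\]
By \eqref{mtp} and Jensen's inequality, $\E(\N_\cC(E)/|\cC|)^2\leq\E\,e^2$. So $v\N_\cC(E)/|\cC|$ has conditional second moment at most $Cv^{5/2}E^{5/3}\leq C$. By Theorem~\ref{inputH}(2) and Lemma~\ref{det}(3), it converges in law to $S^{-1}\N_\cT(A_2(\ep S)^{3/2})$. Here the argument of $\N_\cT$ is almost surely not an eigenvalue, because $S$ has a density and is independent of $\cT$. Thus
\begin{align*}
\lim_{E\to0^+}\frac1E\,\E\big[e;\ |\cC|\geq v\big]
&=\frac{A_1}{2\ep^{3/2}}\int_1^\infty\E\,\N_\cT\big(A_2(\ep z)^{3/2}\big)\frac{dz}{z^{5/2}}
=\frac{A_1A_2}{3}\int_{A_2\ep^{3/2}}^\infty\E\,\N_\cT(\lambda)\,\frac{d\lambda}{\lambda^2}.
\end{align*}
We have $\int_0^\infty\N_\cT(\lambda)\lambda^{-2}d\lambda=\sum_{j\geq1}1/\lambda_j$. Letting $\ep\to0$ and using Proposition~\ref{tailH} and \eqref{trace}, we obtain
\begin{equation}\label{constH}
\lim_{E\to0^+}\frac{N(E)-N(0)}{E}=\frac{A_1A_2}{6}\ \E\iint d_\cT\,d\mu_\cT\,d\mu_\cT=\frac{A_1A_2}{6}\sqrt{\frac\pi8}.
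\end{equation}
For the last equality, recall that $\cT$ is invariant in law under re-rooting at a uniform point \cite{Al}. The expectation is therefore the mean area under the Brownian excursion, which is $\sqrt{\pi/8}$.

It remains to compute $a_*$. Let $H$ be the height of $\cT$. It is the maximum of the excursion, so $\E H=\sqrt{\pi/2}$. By Theorem~\ref{inputH}(1) and (2),
\[
\lim_{u\to\infty}u\,\PP\Big(\max_xR(0,x)\geq u,\ |\cC|\geq\ep u^2\Big)=\frac{A_1}{\sqrt\ep}\,\PP\big(A_2\sqrt{\ep S}\,H\geq1\big)=A_1\,\E\min\{\ep^{-1/2},A_2H\}.
\]
Resistance is bounded by intrinsic distance. So by Lemma~\ref{thin}, the corresponding expression with $|\cC|<\ep u^2$ is at most $C\exp(-c/\ep)$. Hence $a_*=A_1A_2\sqrt{\pi/2}$, and the limit \eqref{constH} equals $a_*/12$. \qed

\section{Resistance Estimates in the Plane}\label{secR}

For the rest of the paper we work in the plane. Let $\pi(a,b)$ be the probability of an open crossing of the annulus $B(0,b)\setminus B(0,a)$. We set $\pi(a,b)=1$ if $b\leq a$, and $\pi(b)=\pi(1,b)$. We use the following standard consequences of the Russo--Seymour--Welsh, Harris and van den Berg--Kesten inequalities; see \cite{No}. They hold for both colours.
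\begin{enumerate}[(P1)]
\item The annulus $B(0,2a)\setminus B(0,a)$ contains an open circuit around $0$ with probability at least $c$. Hence, for large $n$, with probability at least $c$ there is an open cluster of diameter at least $n/100$ contained in $n[0.45,0.55]^2$.
\item For $1\leq a\leq b$, we have $\pi(a,b)\asymp\pi(b)/\pi(a)$ and $\pi(2b)\asymp\pi(b)$.
\item For a box $Q$, the maximal number of disjoint open paths from $Q$ to $\partial(3Q)$ has an exponential tail, uniformly in $Q$. Hence, for fixed $\ep>0$, the number of clusters of $\omega_{\Lambda_n}$ of diameter at least $\ep n$ has an exponential tail, uniformly in $n$.
\end{enumerate}
Since $M_n\asymp n^2\pi(n)$ and $\frac1{10}<2-d_f<\frac19$, Potter's bounds \cite[Theorem 1.5.6]{BGT} and Appendix~\ref{appA} give
\begin{equation}\label{arm}
c(a/b)^{1/9}\leq\pi(a,b)\leq C(a/b)^{1/10},\qquad 1\leq a\leq b .
\end{equation}

For a box $Q$ of side $s$, let $V(Q)$ be the number of $x\in Q$ with $\diam\cC(x)\geq s$. We recall the volume bounds (compare \cite{Ke})
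\begin{equation}\label{vol}
\sum_{x,y\in Q}\PP(x\lr y)\leq CM_s^2,\qquad\qquad \|V(Q)\|_4\leq CM_s .
\end{equation}
To see them, take distinct $x_1,\dots,x_k\in Q$ with $2\leq k\leq4$, and let $d_i$ be the distance from $x_i$ to the nearest other point. The events that $x_i$ is joined to distance $\lfloor d_i/3\rfloor$ are independent. By (P2) and \eqref{arm}, their joint probability is at most $C\pi(s)^k\sum_{i\neq j}(s/\|x_i-x_j\|)^{k/9}$. The sum of this over all choices of the points is at most $CM_s^k$. Repeated points contribute lower powers of $M_s$.

\subsection{The largest resistance in a box}

For a box $Q$, let $\rho^*(Q)$ be the maximum of $\rho(\cC)$ over all clusters of $\omega_Q$. Theorem~\ref{inputP} controls only the macroscopic ones. To reach the others we show that the tail of $\rho^*$ is submultiplicative. The argument is in the spirit of Hutchcroft's inequality for the largest cluster volume \cite{Hu1}. Strong concentration estimates for resistances are also obtained in \cite{DMMY}; we derive what we need from Theorem~\ref{inputP} alone.

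\begin{lem}\label{submult}
For every box $Q$, real $a\geq1$ and integer $k\geq1$,
\[
\PP\big(\rho^*(Q)\geq54ka\big)\leq\PP\big(\rho^*(Q)>a\big)^k .
\]
\end{lem}

\begin{proof}
Suppose that $R(x,y)\geq54ka$ in a cluster $\cC$ of $\omega_Q$. Let $h$ be the voltage of the unit current from $x$ to $y$, so that $h(y)=0$, $h(x)=R(x,y)$ and $\Delta_\cC h=\delta_x-\delta_y$. Along an edge, $h$ changes by at most $1$. For $1\leq j\leq6k$ we can therefore choose $x_j\in\cC$ with $|h(x_j)-9aj|\leq\frac12$. Let $D_j$ be the connected component of $x_j$ in $\{z\in\cC:|h(z)-h(x_j)|<3a\}$. These sets are disjoint and pairwise nonadjacent. Since $y\notin D_j$, some $z_j\in\cC\setminus D_j$ is adjacent to $D_j$.

Let $u_j=1-|h-h(x_j)|/(3a)$ on $D_j$, and $u_j=0$ elsewhere. Let $h_j$ be the truncation of $h$ to the interval $[h(x_j)-3a,h(x_j)+3a]$. On each edge, $3a|\nabla u_j|\leq|\nabla h_j|\leq|\nabla h|$ and $\nabla h_j\nabla h\geq0$. Therefore
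\[
\cE(u_j)\leq\frac{\langle h_j,\Delta_\cC h\rangle}{9a^2}=\frac{h_j(x)-h_j(y)}{9a^2}\leq\frac2{3a}.
\]
Let $\bar D_j$ consist of $D_j$ and all its lattice neighbours in $Q$. In any configuration that agrees with $\omega$ on $\bar D_j$, the function $u_j$ has the same energy and $x_j\lr z_j$. So $R(x_j,z_j)\geq3a/2$ in that configuration. In other words, the states on $\bar D_j$ force the event $\{\rho^*(Q)>a\}$.

Join $i$ to $j$ when $\bar D_i\cap\bar D_j\neq\emptyset$. We claim that this graph is planar. The six neighbours of a site form a cycle, so a site is adjacent to at most three of the sets $D_j$. Contract each $D_j$ to a point, and replace each site adjacent to two or three of them by an edge or a triangle. These operations preserve planarity, which proves the claim.

A planar graph is $6$-colourable, so $k$ of the sets $\bar D_j$ are pairwise disjoint. Thus $\{\rho^*(Q)>a\}$ occurs $k$ times on disjoint sets of sites. By Reimer's inequality \cite{Re}, this has probability at most $\PP(\rho^*(Q)>a)^k$.
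\end{proof}

\begin{prop}\label{rho}
We have $\|\rho^*(\Lambda_n)\|_4\leq CR_n$ for all $n$.
\end{prop}

\begin{proof}
Let $a_n$ be the least $a\geq1$ with $\PP(\rho^*(\Lambda_n)>a)\leq\frac12$. By Lemma~\ref{submult}, it suffices to bound $a_n/R_n$.

Fix $K\geq2$, let $n$ be large, and put $n'=\lceil n/K\rceil$. There are at most $CK^2$ boxes of side $n'$ in $\Lambda_n$ such that every subset of $\Lambda_n$ of diameter at most $n'/3$ lies in one of them. A cluster of $\omega_{\Lambda_n}$ that lies in such a box $Q$ is a cluster of $\omega_Q$. By Lemma~\ref{submult} and a union bound, with probability at least $\frac34$ all clusters of diameter at most $n'/3$ satisfy $\rho(\cC)\leq C_1(\log K)a_{n'}$, where $C_1$ is independent of $K$.

By (P3), with high probability the remaining clusters are among a bounded number of the $X_n^{(m)}$. By Theorem~\ref{inputP}, with probability at least $\frac34$ they all satisfy $\rho(\cC)\leq C_KR_n$. Hence
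\[
a_n\leq\max\{C_KR_n,\ C_1(\log K)\,a_{n'}\}.
\]
Choose $K$ with $C_1(\log K)K^{-\beta}<1$. Since $R_{n'}/R_n\to K^{-\beta}$, we get $a_n/R_n\leq\max\{C_K,a_{n'}/R_{n'}\}$ for all large $n$. The bound follows by induction.
\end{proof}

\subsection{Summing over all clusters}

For a box $Q$, set $W(Q)=\sum_\cC|\cC|\rho(\cC)$, where the sum runs over the clusters of $\omega_Q$.

\begin{prop}\label{W}
For every box $Q$ of side $n$, we have $\N_{\omega_Q}(E)\leq E\,W(Q)$ and $\|W(Q)\|_2\leq CT_n$.
\end{prop}

\begin{proof}
The first bound is \eqref{trace}. For the second, let $2^j\leq n$ and cover $Q$ by at most $C(n/2^j)^2$ boxes $q$ of side $2^j$. For each $q$, the clusters that meet $q$ and have diameter in $[2^j,2^{j+1})$ all lie in one deterministic box $q'\subset Q$ of side $\min\{5\cdot2^j,n\}$. Their sites in $q$ contribute at most $V(q)\rho^*(q')$ to $W(Q)$. By \eqref{vol}, Proposition~\ref{rho} and H\"older's inequality,
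\[
\|W(Q)\|_2\leq C\sum_{2^j\leq n}(n/2^j)^2\,T_{2^j}.
\]
This is at most $CT_n$, because $T_n$ is regularly varying of index $d_w>2$.
\end{proof}

\section{Weyl Law on the Lattice}\label{secL}

\subsection{Decoupling a box from a long connection}

Let $Q\subset Q^*$ be concentric boxes. Call a family $\cP$ of sets of sites \emph{admissible} for $Q^*$ if it is closed under taking supersets, contains no subset of $Q^*$, and has the following property. If a set contains a circuit lying in $Q^*$, then adding the sites inside that circuit does not affect its membership in $\cP$. We need three examples:
\begin{itemize}
\item the sets containing a given site $y\notin Q^*$;
\item the sets of diameter at least $L$;
\item the sets reaching distance $L$ from a given $x\in Q$.
\end{itemize}
In the last two, $L$ is at least the side of $Q^*$.

Let $\cA_\cP$ be the event that the cluster of $Q$ belongs to $\cP$ after all sites of $Q$ are declared open. It is independent of the states in $Q$, and it contains $\{\cC(x)\in\cP\}$ for every $x\in Q$. The next lemma is a form of the one-arm coupling of Garban, Pete and Schramm \cite{GPS}, which goes back to Kesten \cite{Ke}.

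\begin{lem}\label{mix}
For each box $Q$ there are numbers $w_x(\eta)\in[0,1]$, indexed by $x\in Q$ and configurations $\eta$ on $Q$, with the following property. Let the side of $Q^*$ be $K$ times that of $Q$, let $\cP$ be admissible for $Q^*$, and let $\xi$ be any configuration outside $Q^*$. Then
\[
\big|\PP(\cC(x)\in\cP\mid\eta,\xi)-w_x(\eta)\,\PP(\cA_\cP\mid\xi)\big|\leq CK^{-1/10}\,\PP(\cA_\cP\mid\xi).
\]
Both terms on the left vanish unless $x\lr\partial Q$ in $\eta$.
\end{lem}

\begin{proof}
Fix $x$ and $\eta$. When $\PP(\cA_\cP\mid\xi)>0$, put $u(\cP,\xi)=\PP(\cC(x)\in\cP\mid\eta,\xi,\cA_\cP)$. We show that two such values $u(\cP_1,\xi_1)$ and $u(\cP_2,\xi_2)$ differ by at most $CK^{-1/10}$.

Sample configurations $\omega^0,\omega^1,\omega^2$ on $Q^*\setminus Q$, where $\omega^0$ has law $\PP$ and $\omega^i$ has law $\PP(\,\cdot\mid\xi_i,\cA_{\cP_i})$. We reveal one site at a time, using the same fresh uniform variable for all three. By the Harris inequality, the next site is open in $\omega^i$ with conditional probability at least $\frac12$. So we can keep $\omega^0\leq\omega^1,\omega^2$. First reveal $\partial Q^*$, and then keep revealing the neighbours of revealed sites that are closed in $\omega^0$.

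By \eqref{arm}, outside an event of probability $CK^{-1/10}$ there is no closed crossing of $Q^*\setminus Q$ in $\omega^0$. In that case, when the exploration stops, it has revealed an $\omega^0$-open circuit $\gamma$ around $Q$ and no site inside $\gamma$. The circuit is open in $\omega^1$ and $\omega^2$ as well.

Given that $\gamma$ is open, $\cA_{\cP_i}$ is the intersection of two events. The first is that $Q$, declared open, is joined to $\gamma$, and it depends on the sites inside $\gamma$. The second is that the cluster of $\gamma$ belongs to $\cP_i$, and by admissibility it depends on the sites outside $\gamma$. Hence $\omega^1$ and $\omega^2$ have the same conditional law inside $\gamma$, and we take them equal there. With $\eta$ on $Q$, the event $\{\cC(x)\in\cP_i\}$ is now $\{x\lr\gamma\}$ for both $i$. This proves the bound.

A value of $u$ for a larger box $Q^*$ is an average of values for a smaller one. So the closed intervals spanned by the possible values decrease as $Q^*$ grows. We let $w_x(\eta)$ be their common point. If $x$ is not joined to $\partial Q$ in $\eta$, then all the values are $0$.
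\end{proof}

Write $\mathcal L_x(L)=\{\diam\cC(x)\geq L\}$, and let $\cA_L$ be the event $\cA_\cP$ for the sets of diameter at least $L$. If $Q$ has side comparable to $s$, then $\PP(\cA_L)\leq C\pi(s,L)$. Averaging over $\xi$ in the lemma gives
\begin{equation}\label{wlim}
w_x(\eta)=\lim_{L\to\infty}\frac{\PP(\mathcal L_x(L)\mid\eta)}{\PP(\cA_L)}.
\end{equation}
In particular $\bar w=\E\,w_x$ does not depend on $x\in Q$, and $\bar w\geq c\pi(s)$ by (P2). Formula \eqref{wlim} holds equally for the sets reaching distance $L$ from $x$. Therefore every function $F$ of the states in $Q$ satisfies
\begin{equation}\label{iic}
\E_x^{\IIC}F=\frac{\E[Fw_x]}{\bar w}=\lim_{L\to\infty}\E[F\mid\mathcal L_x(L)].
\end{equation}

\subsection{Localization by minimal cuts}

Fix $E>0$ and an integer $s\geq1$, and set
\[
U=1+ET_s .
\]
A \emph{tile} is a translate of $\Lambda_s$ by an element of $s\Z^2$. For each tile $q$, let $S_q$ be a smallest set of edges of $\omega_{3q}$ that separates $q$ from $\partial(3q)$. We choose it as a function of $\omega_{3q}$, by a translation-covariant rule. By Menger's theorem and (P3), $Y_q=|S_q|$ has an exponential tail, uniformly in $s$.

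Let $\omega^s$ be $\omega$ with all the sets $S_q$ deleted, and put
\[
f(x)=\langle\delta_x,\one_{(0,E]}(\Delta_{\omega^s})\delta_x\rangle,\qquad F_q=\sum_{x\in q}f(x),\qquad \kappa=\frac1{s^2}\sum_{x\in q}\E_x^{\IIC}f(x).
\]
The components of $\omega^s$ that meet $q$ lie in $3q$. They, and hence $f|_q$, are determined by the states in $7q$. They are also components of the graph obtained from $\omega_{3q}$ by deleting the cut edges. So Lemma~\ref{det}(1) and Proposition~\ref{W} give
\begin{equation}\label{F}
F_q\leq E\,W(3q)+\sum_{q'\subset5q}Y_{q'},\qquad\qquad\|F_q\|_2\leq CU .
\end{equation}

We apply Lemma~\ref{mix} with $Q=7q$. For $x\in q$, the weight $w_x$ vanishes unless $x\lr\partial Q$. Hence $\bar w\asymp\pi(s)$, that is, $s^2\bar w\asymp M_s$. By \eqref{iic},
\begin{equation}\label{centre}
\kappa=\frac1{s^2\bar w}\sum_{x\in q}\E[f(x)w_x],\qquad\text{or equivalently}\qquad\sum_{x\in q}\E\big[(f(x)-\kappa)w_x\big]=0 .
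\end{equation}

\begin{prop}\label{first}
For all $E>0$ and $s,L\geq1$:
\begin{enumerate}[(1)]
\item $s^2\,\E[e(0);\mathcal L_0(L)]\leq CU\pi(s,L)$;
\item $|\nu(E)-\kappa|\leq C/M_s$ and $\kappa\leq CU/M_s$;
\item $M_s\,\nu(E)\geq c\,s^2\,\E[e(0);\mathcal L_0(100s)]-C$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $k(x)$ be the number of deleted edges at $x$. By Lemma~\ref{det}(1), every cluster satisfies $|\sum_\cC e-\sum_\cC f|\leq\sum_\cC k$. The event $\mathcal L_x(L)$ depends only on the cluster of $x$. So \eqref{mtp}, applied to $e$, $f$ and $k$ multiplied by its indicator, gives
\begin{equation}\label{ef}
\Big|s^2\,\E[e(0);\mathcal L_0(L)]-\sum_{x\in q}\E[f(x);\mathcal L_x(L)]\Big|\leq\sum_{x\in q}\E[k(x);\mathcal L_x(L)]\leq C\,\PP(\cA_L).
\end{equation}
In the last step we used $\mathcal L_x(L)\subset\cA_L$, and that $\sum_{x\in q}k(x)\leq2\sum_{q'\subset3q}Y_{q'}$ is independent of $\cA_L$. In the same way $\sum_{x\in q}\E[f(x);\mathcal L_x(L)]\leq\E F_q\cdot\PP(\cA_L)$. With \eqref{F}, this proves (1).

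Dividing \eqref{ef} by $s^2\PP(\mathcal L_0(L))$ and using \eqref{wlim} and \eqref{iic}, we find
\[
\limsup_{L\to\infty}\big|\E[e(0)\mid\mathcal L_0(L)]-\kappa\big|\leq\frac C{s^2\bar w}\leq\frac C{M_s}.
\]
The moments $\langle\delta_0,\Delta_\omega^j\delta_0\rangle$ are local functions, and the spectrum lies in $[0,12]$. By \eqref{iic}, the expected spectral measure of $\delta_0$ given $\mathcal L_0(L)$ therefore converges weakly to $d\nu$. Its atom at $0$ is at most $1/L$. Thus $\E[e(0)\mid\mathcal L_0(L)]\to\nu(E)$ if $\nu$ is continuous at $E$. This proves the first bound in (2) for such $E$. It extends to all $E$, because $\nu$ and $\kappa$ are right-continuous in $E$. The second bound follows from \eqref{F} and \eqref{centre}.

For (3), let $x\in q$ and $L\geq100s$. Consider three increasing events: $\mathcal L_x(100s)$, an open circuit around $x$ in $B(x,20s)\setminus B(x,10s)$, and an open crossing of $B(x,2L)\setminus B(x,10s)$. Together they imply $\mathcal L_x(L)$. The last two are independent of the states $\eta$ in $7q$. The Harris inequality, applied conditionally on $\eta$, and \eqref{wlim} give
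\[
w_x(\eta)\geq c\,\PP(\mathcal L_x(100s)\mid\eta).
\]
By \eqref{centre}, $M_s\kappa\geq c\sum_{x\in q}\E[f(x);\mathcal L_x(100s)]$. Now (3) follows from \eqref{ef} and (2).
\end{proof}

\subsection{Proof of Theorem \ref{thmL}}

J\'arai \cite{Ja} showed that a large cluster, seen from a typical vertex, looks like the incipient infinite cluster. Cabezas, Croydon and Fribergh \cite{CCF} prove a law of large numbers for a fixed local observable in high dimensions, by expanding a sum of squares over clusters into two-point events. We use the same expansion. Here the observable is $f$, and its range $s$ has to grow as the energy decreases.

\begin{prop}\label{second}
For all $E>0$ and $1\leq s\leq n/1000$,
\[
\E\sum_\cC\big(\N_\cC(E)-\nu(E)|\cC|\big)^2\leq C\Big(\frac{M_n}{M_s}\Big)^2\Big(1+U^2(s/n)^{1/20}\Big),
\]
where the sum runs over the clusters of $\omega_{\Lambda_n}$.
\end{prop}

\begin{proof}
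We consider the tiles $q$ for which $3q$ meets $\Lambda_n$. For two of them, let $D$ be the distance between their centres, and put $p(q,q')=\pi(s,s+D)^2$. If $D\geq30s$, a path from $7q$ to $7q'$ crosses two disjoint annuli with radii comparable to $s$ and $D$. These crossings are independent of the states in $7q\cup7q'$ and have joint probability at most $Cp(q,q')$. By (P2) and \eqref{arm}, $p(q,q')\leq C\pi(s,n)^2(n/(s+D))^{2/9}$. Since $(n/s)^2\pi(s,n)\asymp M_n/M_s$, for each $q$ and $t\geq s$ we get
\begin{equation}\label{psum}
\sum_{q':\,D\leq t}p(q,q')\leq C\Big(\frac sn\Big)^2\Big(\frac{M_n}{M_s}\Big)^2\Big(\frac tn\Big)^{16/9},\qquad\qquad\sum_{q,q'}p(q,q')\leq C\Big(\frac{M_n}{M_s}\Big)^2 .
\end{equation}

\emph{Step 1: reduction to a sum of local terms.} Define $\tilde f$ and $\tilde F_q$ in the same way as $f$ and $F_q$, using the restriction of $\omega^s$ to $\Lambda_n$. Then $\tilde f|_q$ depends only on the states in $7q$, and it equals $f|_q$ if $3q\subset\Lambda_n$. We still have $\|\tilde F_q\|_2\leq CU$: in the proof of \eqref{F}, replace $3q$ by a box of side $3s$ that contains $3q\cap\Lambda_n$ and lies in $\Lambda_n$. With $g=\tilde f-\kappa$, write
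\[
\N_\cC(E)-\nu(E)|\cC|=\Big(\N_\cC(E)-\sum_{x\in\cC}\tilde f(x)\Big)+(\kappa-\nu(E))|\cC|+\sum_{x\in\cC}g(x)=:I_1+I_2+I_3 .
\]
By Lemma~\ref{det}(1), $|I_1|$ is at most the number of cut edges in $\cC$. So
\[
\E\sum_\cC I_1^2\leq\sum_{q,q'}\E[Y_qY_{q'};\,3q\lr3q']\leq C\sum_{q,q'}p(q,q')\leq C(M_n/M_s)^2 .
\]
The same bound holds for $I_2$, by \eqref{vol} and Proposition~\ref{first}(2). Finally,
\[
\sum_\cC I_3^2=\sum_{q,q'}Z_{q,q'},\qquad Z_{q,q'}=\sum_{x\in q,\ y\in q'}g(x)g(y)\,\one\{x\lr y\text{ in }\Lambda_n\}.
\]

\emph{Step 2: a bound for all pairs.} We claim that
\begin{equation}\label{allpairs}
\E|Z_{q,q'}|\leq CU^2p(q,q').
\end{equation}
Indeed, $2|Z_{q,q'}|\leq Z_{q,q}+Z_{q',q'}$ and $Z_{q,q}\leq2\tilde F_q^2+2\kappa^2\sum_\cC|\cC\cap q|^2$. By \eqref{vol} and Proposition~\ref{first}(2), the latter has expectation at most $CU^2$. This proves \eqref{allpairs} for $D<30s$. For $D\geq30s$, put
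\[
G_q=\sum_{x\in q}|g(x)|\,\one\{x\lr\partial(7q)\}\leq\tilde F_q+\kappa V(q).
\]
It depends only on the states in $7q$, and $\E\,G_q\leq CU$. Since $|Z_{q,q'}|\leq G_qG_{q'}\one\{7q\lr7q'\}$, independence gives \eqref{allpairs}.

\emph{Step 3: cancellation for most pairs.} Let $J\geq31$ be the largest odd integer not exceeding $\sqrt{n/s}$. Call $(q,q')$ \emph{good} if $Jq\subset\Lambda_n$ and $D\geq Js$. For a good pair, condition on the states outside $Jq$. This fixes $g(y)$ for $y\in q'$. Apply Lemma~\ref{mix} with $Q=7q$, $Q^*=Jq$ and the family $\cP_y$ of sets containing $y$. For $\xi$ we take the given states, with all sites outside $\Lambda_n$ closed. The main term vanishes by \eqref{centre}, so
\[
\Big|\E\Big[\sum_{x\in q}g(x)\one\{x\lr y\text{ in }\Lambda_n\}\ \Big|\ \xi\Big]\Big|\leq CJ^{-1/10}\,\E G_q\cdot\PP(\cA_{\cP_y}\mid\xi).
\]
The event $\cA_{\cP_y}$ implies both $y\lr\partial(7q')$ and the two annulus crossings above. Multiplying by $|g(y)|$, summing over $y\in q'$ and taking expectations, we obtain
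\[
|\E Z_{q,q'}|\leq CJ^{-1/10}\,\E G_q\,\E G_{q'}\,p(q,q')\leq CJ^{-1/10}U^2p(q,q').
\]

The proportion of tiles with $Jq\not\subset\Lambda_n$ is at most $CJs/n$. So by \eqref{psum}, the sum of $p(q,q')$ over the pairs that are not good is at most $C(Js/n)(M_n/M_s)^2$. Using \eqref{allpairs} for these pairs, we conclude that
\[
\E\sum_\cC I_3^2\leq CU^2\big(J^{-1/10}+Js/n\big)(M_n/M_s)^2\leq CU^2(s/n)^{1/20}(M_n/M_s)^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmL}]
Let $\lambda=ET_n$ be large and take $s=\lceil n\lambda^{-0.993/d_w}\rceil$. Since $\lambda\leq T_n$, we have $n/s\asymp\lambda^{0.993/d_w}$, and $s\leq n/1000$. By Potter's bounds,
\[
M_n/M_s=\lambda^{0.993\,\theta+o(1)},\qquad U=1+\lambda T_s/T_n=\lambda^{0.007+o(1)},
\]
where $o(1)\to0$ as $\lambda\to\infty$, uniformly in $n$. Since $d_w\leq155/48$, we have $0.993/(20d_w)>0.015$. Hence $U^2(s/n)^{1/20}$ is bounded. Since $\theta\geq91/155$, we have $0.014\,\theta>1/125$. Hence $(M_n/M_s)^2\leq C\lambda^{2\theta-1/125}$, and Proposition~\ref{second} completes the proof.
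\end{proof}

\section{Passage to the Scaling Limit}\label{secS}

Call $\lambda>0$ \emph{regular} if it is almost surely not an eigenvalue of any $X^{(m)}$. All but countably many $\lambda$ are regular. In this section we fix a regular $\lambda\geq1$, set $n=r(E/\lambda)$ and let $E\to0^+$. By regular variation,
\begin{equation}\label{scales}
ET_n\to\lambda,\qquad ET_{r(E)}\to1,\qquad n/r(E)\to\lambda^{1/d_w},\qquad M_n/M_{r(E)}\to\lambda^\theta .
\end{equation}

\subsection{Clusters of bounded rescaled diameter}

Fix a continuous $\psi\geq0$ with integral $1$, supported in $[\frac13,\frac23]^2$ and positive on $[0.45,0.55]^2$. Let $\chi:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[\frac1{100},\frac18]$ and to $0$ on $[\frac14,\infty)$. For a measured resistance space $X$ with a map $\iota$ into the plane, set
\[
\Phi_\chi(X)=\frac{\chi(\diam\iota(X))}{|X|}\int\psi\circ\iota\,d\mu,\qquad\qquad I_\chi(\lambda)=\frac12\sum_{m\geq1}\E\big[\Phi_\chi(X^{(m)})\,\N_{X^{(m)}}(\lambda)\big].
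\]

\begin{lem}\label{middle}
As $E\to0^+$,
\[
n^2\,\E\big[e(0)\,\chi(\diam\cC(0)/n)\big]\to I_\chi(\lambda)<\infty .
\]
Moreover, $I_\chi(\lambda)\to\infty$ as $\lambda\to\infty$.
\end{lem}

\begin{proof}
We have $\sum_x\psi(x/n)\sim n^2$. For large $n$, the graphs $\omega$ and $\omega_{\Lambda_n}$ have the same clusters of diameter less than $n/4$ meeting $n[\frac13,\frac23]^2$. By \eqref{mtp} and the symmetry between the colours, the left side is therefore $1+o(1)$ times
\begin{equation}\label{summ}
\frac12\sum_{m\geq1}\E\big[\Phi_\chi(X_n^{(m)})\,\N_{X_n^{(m)}}(ET_n)\big].
\end{equation}
By Proposition~\ref{W}, $\sum_m\N_{X_n^{(m)}}(ET_n)$ has $L^2$ norm at most $C\lambda$. So each term of \eqref{summ} converges, by Theorem~\ref{inputP} and Lemma~\ref{det}(3).

It remains to control the terms with $m>m_0$. For an integer $k\geq1$, \eqref{trace}, \eqref{mtp} and Proposition~\ref{W} give
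\[
\E[e(0);\diam\cC(0)\leq k]\leq E\cdot\E[\rho(\cC(0));\diam\cC(0)\leq k]\leq\frac{E\cdot\E\,W(3\Lambda_k)}{k^2}\leq\frac{CET_k}{k^2}.
\]
Hence the clusters of diameter at most $\ep n$ contribute at most $C\lambda\ep^{d_w-2}+o(1)$ to \eqref{summ}. The other clusters with $m>m_0$ contribute at most
\[
C\lambda\,\PP\big(\Lambda_n\text{ has more than $m_0$ clusters of diameter at least }c\ep n\big)^{1/2},
\]
by the Cauchy--Schwarz inequality. By (P3), this tends to $0$ as $m_0\to\infty$, uniformly in $n$. Since $d_w>2$, the first assertion follows.

By (P1), (P3) and Theorem~\ref{inputP}, there is an $m$ such that, with positive probability, the image of $X^{(m)}$ lies in $[0.45,0.55]^2$ and has diameter at least $\frac1{100}$. On this event $\Phi_\chi(X^{(m)})>0$. The image is connected, being a limit of rescaled clusters, so $X^{(m)}$ is infinite. Its measure has full support, so it has infinitely many eigenvalues. The second assertion follows by monotone convergence.
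\end{proof}

\subsection{Proof of Theorems \ref{thmD} and \ref{thmW}}

\emph{The function $N$.} Choose $\chi$ equal to $1$ on $[0,\frac18]$. Proposition~\ref{first}(1), with $s=r(E)$ and $L=n/8$, gives
\[
0\leq r(E)^2\big(N(E)-N(0)\big)-r(E)^2\,\E\big[e(0)\chi(\diam\cC(0)/n)\big]\leq C\pi(r(E),n).
\]
By Lemma~\ref{middle}, \eqref{arm} and \eqref{scales}, all limit points of $r(E)^2(N(E)-N(0))$ lie in the interval
\[
\big[\lambda^{-2/d_w}I_\chi(\lambda),\ \lambda^{-2/d_w}I_\chi(\lambda)+C\lambda^{-1/(10d_w)}\big].
\]
For large regular $\lambda$ this interval lies in $(0,\infty)$, and its length tends to $0$ as $\lambda\to\infty$. So there is exactly one limit point $c_1\in(0,\infty)$. This is the first formula in \eqref{dos}.

\medskip\noindent\emph{The function $\nu$.} By Proposition~\ref{first}(2) with $s=r(E)$, the function $\nu(E)M_{r(E)}$ is bounded as $E\to0^+$. Let $b$ be one of its limit points. Along the corresponding sequence, $\nu(E)M_n\to b\lambda^\theta$ by \eqref{scales}. We apply Theorem~\ref{thmL} to both colours and pass to the limit, using Theorem~\ref{inputP}, Lemma~\ref{det}(3) and Fatou's lemma. This gives
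\begin{equation}\label{L2}
\sum_{m\geq1}\E\Big(\N_{X^{(m)}}(\lambda)-b\,|X^{(m)}|\,\lambda^\theta\Big)^2\leq C\lambda^{2\theta-1/125}
\end{equation}
for all large regular $\lambda$. By right-continuity and Fatou's lemma, it holds for all large $\lambda$. If $b'$ is another limit point, then \eqref{L2} gives $(b-b')^2\,\E|X^{(1)}|^2\leq C\lambda^{-1/125}$ for all large $\lambda$. So $b=b'$, and $\nu(E)M_{r(E)}$ converges to some $c_2\in[0,\infty)$.

To see that $c_2>0$, choose $\chi$ vanishing on $[0,\frac1{200}]$. Put $\delta=1/20000$ and $s=\lfloor\delta n\rfloor$. In the limit, Proposition~\ref{first}(3) and Lemma~\ref{middle} give
\[
c_2\,\delta^{d_f}\lambda^\theta\geq c\,\delta^2I_\chi(\lambda)-C .
\]
The right side is positive for large $\lambda$. This completes the proof of Theorem~\ref{thmD}.

\medskip\noindent\emph{Weyl's law.} By \eqref{L2} and Chebyshev's inequality,
\[
\PP\Big(\big|\N_{X^{(m)}}(\lambda)-c_2|X^{(m)}|\lambda^\theta\big|>\lambda^{\theta-1/500}\Big)\leq C\lambda^{-1/250}.
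\]
Along $t_j=j^{500}$ these probabilities are summable. By the Borel--Cantelli lemma, the formula of Theorem~\ref{thmW} holds almost surely along $\lambda=t_j$. Since $\N_{X^{(m)}}$ is nondecreasing and $t_{j+1}^\theta-t_j^\theta=O(t_j^{\theta-1/500})$, it holds for all $\lambda\to\infty$. \qed

\appendix
\section{Regular Variation of the Normalizing Constants}\label{appA}

This appendix uses only Theorem~\ref{inputP}, (P1), (P3) and the one-arm exponent $\pi(n)=n^{-5/48+o(1)}$ of Lawler, Schramm and Werner \cite{LSW}.

\begin{lem}
The sequences $R_n$ and $M_n$ are regularly varying, of indices $\beta$ and $d_f$.
\end{lem}

\begin{proof}
Let $\Psi$ be a $[0,1]$-valued function of a compact planar set, continuous in the Hausdorff metric. We choose it equal to $1$ on the subsets of $[0.45,0.55]^2$ of diameter at least $\frac1{100}$, and equal to $0$ except on subsets of $[\frac14,\frac34]^2$ of diameter at least $\frac1{200}$. Define a finite measure on $(0,\infty)$ by
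\[
\sigma_n=\E\sum_\cC\Psi(\cC/n)\,\delta_{\rho(\cC)},
\]
where the sum runs over the open and closed clusters of $\Lambda_n$. For large $n$, the sum is unchanged if $\Lambda_n$ is replaced by $\Lambda_{n'}$ with $n'\geq n$.

By Theorem~\ref{inputP} and (P3), the image of $\sigma_n$ under division by $R_n$ converges weakly to a finite measure. The limit is carried by $(0,\infty)$, because a space whose image has positive diameter is not a point. It is nonzero by (P1).

Now let $n'\geq n$ with $n'/n\to a$, and apply the same facts in $\Lambda_{n'}$. The image of $\sigma_n$ under division by $R_{n'}$ converges to a nonzero finite measure on $(0,\infty)$ that depends only on $a$. Therefore $R_{n'}/R_n$ stays bounded away from $0$ and $\infty$, and each of its limit points dilates the second limit measure into the first. There is only one such dilation factor, so $R_{n'}/R_n$ has a positive limit that depends only on $a$.

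By the characterization theorem \cite[Theorem 1.4.1]{BGT}, the function $x\mapsto R_{\lfloor x\rfloor}$ is regularly varying. Its index is $\beta$, because $R_n=n^{\beta+o(1)}$. The same argument with $|\cC|$ in place of $\rho(\cC)$ applies to $M_n$, whose index is $2-\frac5{48}=d_f$.
\end{proof}

\end{document}
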